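# Alexandrov's theorem in rank one symmetric spaces of large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In all but finitely many rank one symmetric spaces of noncompact type, every closed connected embedded hypersurface of constant mean curvature is a geodesic sphere. In the remaining spaces the same holds when the mean curvature is large. No stability, convexity, symmetry or topological hypothesis is made.

## 1. Introduction

Alexandrov [A] proved that a closed connected embedded hypersurface of constant mean curvature (CMC) in Euclidean or real hyperbolic space is a sphere. Other proofs and extensions are due to Reilly [R], Montiel–Ros [MR] and Brendle [B]. All of them use reflections in hyperplanes or a non-Killing conformal vector field.

The hyperbolic spaces $F\mathrm H^m$, with $F=\mathbb C,\mathbb H,\mathbb O$ and $m\ge2$, have neither. Whether Alexandrov's theorem holds in them is a known open problem (see [Wa], and also [FFR] with its erratum). The lack of reflections also limits the work of de Lima, Manfio and dos Santos [LMS]. They construct spheres and annuli of constant $r$-th mean curvature in $F\mathrm H^m\times\mathbb R$ for every $F$, but their Alexandrov-type uniqueness theorems require a base of constant curvature.

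The best previous results assume more than constant mean curvature.

- In $\mathbb C\mathrm H^m$ the conclusion holds for Hopf hypersurfaces, by Miquel [Mi] and Wang [Wa].
- Kalaj [K] recently proved that isoperimetric regions in $F\mathrm H^m$ are balls. He also proved that smooth bounded domains in $\mathbb C\mathrm H^m$ with stable CMC boundary are balls.

Normalize the sectional curvature to have maximum $-1$. Let $H$ be the sum of the principal curvatures, positive on spheres.

**Theorem.** *There are absolute constants $n_0$ and $H_0$ with the following property. Let $M$ be a rank one symmetric space of noncompact type and dimension $n$. Let $\Sigma\subset M$ be a smooth closed connected embedded hypersurface of constant mean curvature $H$. Then $\Sigma$ is a geodesic sphere if either*

*(a) $n\ge n_0$, or*

*(b) $H\ge H_0$.*

Part (a) settles the problem in $\mathbb C\mathrm H^m$ and $\mathbb H\mathrm H^m$ for all large $m$. Part (b) includes $\mathbb C\mathrm H^2$ and the Cayley plane. The constant $n_0$ is effective but very large. The case $n<n_0$, $H<H_0$ is not settled here.

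**Method.** The 1-jet of a function $u$ with $|\nabla u|<1$ determines an osculating function $\log\cosh\operatorname{dist}(\cdot,c)+\mathrm{const}$, and hence a centre $c$. We define a vector field $X$ that pushes the centres towards a fixed point, and we choose $u$ by solving $\operatorname{div}X=0$ inside $\Sigma$. We then show that this volume-preserving variation strictly decreases area unless $c$ is constant.

The use of an auxiliary Dirichlet problem follows Reilly [R], and the function $\tau$ below is an analogue of Weinberger's $P$-function [We]. The anisotropy of $M$ produces a term that is linear in the Hessian of $u$. We remove it with a second divergence, in the spirit of Jerison–Lee [JL].

## 2. The centre map

The real case is Alexandrov's theorem. So let $M=F\mathrm H^m$ with $F\neq\mathbb R$ and $m\ge 2$, and put
$$\ell=\dim_{\mathbb R}F,\qquad n=\ell m,\qquad h=n+\ell-2 .$$
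Let $\Omega$ be the bounded domain enclosed by $\Sigma$, with outer unit normal $\nu$. We identify symmetric forms with endomorphisms and write $y\odot\xi=\frac12(y\otimes\xi+\xi\otimes y)$.

### Lines

A nonzero tangent vector $y$ lies in a unique $F$-line $L$, of real dimension $\ell$. Let $\pi$ be the orthogonal projection onto $L$, and write $v=v^L+v^\perp$. We use an orthonormal basis $e_0,\dots,e_{n-1}$ with $y=|y|e_0$ and $L=\operatorname{span}(e_0,\dots,e_{\ell-1})$. If $y=0$, choose $e_0$ arbitrarily.

Put $P_y=|y|^2\pi-y\otimes y\ge0$. The Jacobi operator of $y$ is $-(|y|^2I-y\otimes y+3P_y)$. Hence there is a parallel self-adjoint linear map $\mathcal P$ on symmetric forms with $\mathcal P(y\otimes y)=P_y$. We write $\hat C=\mathcal P(C)$.

If $G$ is a linear combination of $I$ and $\pi$, then
$$\mathcal P(GCG)=G\,\mathcal P(C)\,G.\tag{1}$$
For $F=\mathbb C,\mathbb H$, let $J_0=I$ and let $J_1,\dots,J_{\ell-1}$ be the usual complex structures. They commute with $\pi$, and $\hat C=\sum_{a\ge1}J_a^TCJ_a$, which gives (1).

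For $F=\mathbb O$ one has $P_\xi+\xi\otimes\xi=\frac12\sum_{i=0}^9\langle I_i\xi,\xi\rangle I_i$. Here $I_0=I$, and $I_1,\dots,I_9$ are the anticommuting symmetric involutions of the $\mathrm{Spin}(9)$-structure. We may take $I_1=2\pi-I$. Then $GI_iG=\sum_j g_{ij}I_j$ with $(g_{ij})$ symmetric, which again gives (1).

Since $0=P_{G\xi}G\xi=GP_\xi G^2\xi$, we get
$$P_\xi\xi=P_\xi\pi\xi=0\quad\text{for all }\xi.\tag{2}$$

The nonnegative form $P_y$ vanishes on $\{e_1,\dots,e_{\ell-1}\}^\perp$. So its derivative $2\mathcal P(y\odot p)$ in any direction $p$ also vanishes as a form on that subspace. Thus, with an absolute constant,
$$|\hat C(y,p)|\lesssim\sum_{0<a<\ell}|Ce_a|\qquad(|y|,|p|\le1).\tag{3}$$

### Klein coordinates

For $|y|<1$ put
$$s=|y|^2,\qquad z=\sqrt{1-s},\qquad G=z^2\pi+z(I-\pi),\qquad S(y)=I-y\otimes y+P_y .$$
Let $k(x,c)=\log\cosh\operatorname{dist}(x,c)$. A sphere of radius $r$ has principal curvatures $\coth r$ and $2\coth2r$, with multiplicities $n-\ell$ and $\ell-1$. Therefore
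$$\nabla_x^2k=S(\nabla_xk).\tag{4}$$

The *Klein coordinate* centred at $c$ is $w(x)=-\nabla_ck(x,c)$. It maps $M$ diffeomorphically onto the unit ball of $T_cM$. We identify $T_xM$ with $T_cM$ by parallel transport, so that $w=y:=\nabla_xk$. Then for every function $\psi$,
$$dw=G,\qquad d\mathrm{vol}=z^{-h-2}\,d^nw,\qquad G(\partial_w^2\psi)G=\nabla^2\psi-S'(y)[\nabla\psi].\tag{5}$$
The first two formulas follow from $|w|=\tanh r$ and the Jacobi fields $\sinh r$ and $\sinh r\cosh r$. For the third, differentiate (4) in $c$. This shows that the right side vanishes on affine functions of $w$. The two sides also have the same principal part, so they agree.

### The field $X$

For $y\in T_xM$ with $|y|<1$, define the *centre* $c=c(x,y)$ by $\nabla_xk(x,c)=y$. Fix $o\in M$ and $\kappa\ge2$, and put
$$\varphi(x,y)=k(o,c),\qquad p=-\nabla_ck(o,c),\qquad q=p-y .$$
Then $|p|<1$. Since $-y$ is the Klein coordinate of $c$ centred at $x$, (4) and (5) give
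$$\partial_yc=-G^{-1},\qquad \partial_y\varphi=G^{-1}p,\qquad G(\partial_y^2\varphi)G=S(p)-S'(y)[p].$$

On the space of 1-jets $(x,u,y)$ define
$$X=\omega\,\partial_y\varphi=\omega\,G^{-1}p,\qquad \omega=z^2e^{\kappa\varphi-hu}.$$
Write $\partial_\xi$ for the derivative with respect to $y$ in the direction $\xi$. We have $\partial_{Gv}\log\omega=\kappa\langle p,v\rangle-2\langle y,v\rangle$. Hence $\langle\partial_{Gv}X,Gv'\rangle=\omega\,\mathfrak m(v,v')$, where
$$\mathfrak m(v,v')=(I-P_y+P_q)(v,v')+(\kappa-1)\langle p,v\rangle\langle p,v'\rangle+\langle p,v\rangle\langle y,v'\rangle-\langle y,v\rangle\langle p,v'\rangle .\tag{6}$$
The associated quadratic form is positive definite:
$$\|v\|^2:=\mathfrak m(v,v)=v_0^2+z^2\sum_{0<a<\ell}v_a^2+|v^\perp|^2+P_q(v,v)+(\kappa-1)\langle p,v\rangle^2.\tag{7}$$

Call the functions $k(\cdot,c)+\mathrm{const}$ *models*. Each jet with $|y|<1$ belongs to exactly one model. Along a model, $c$, $\varphi$, $p\in T_cM$ and $e^uz$ are constant, and hence so is $z^{-h-2}\omega$. By (5), $X$ then has constant flux density $z^{-h-2}\omega\,p$ in Klein coordinates, so $\operatorname{div}X=0$.

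Now let $u$ be any function with $|\nabla u|<1$. Put $y=\nabla u$ and
$$B=\nabla^2u-S(y),\qquad C=G^{-1}BG^{-1},\qquad C_i=Ce_i,\qquad \hat C_i=\hat Ce_i .$$
The derivative in a direction $\xi$ of a function of the 1-jet equals its derivative along the osculating model, plus its $\partial_{B\xi}$-derivative. In particular,
$$dc=-G^{-1}B,\qquad \operatorname{div}X=\omega\sum_i\mathfrak m(C_i,e_i).\tag{8}$$

If $B=0$ in $\Omega$, then $c$ is constant and $u$ is a model. If also $u=0$ on $\Sigma$, then $\Sigma$ is a geodesic sphere. **It therefore suffices to find $u$ vanishing on $\Sigma$ with $C=0$ in $\Omega$.**

## 3. The Dirichlet problem

**Proposition 1.** *Let $\lambda=\lambda(u,s)\ge0$ be smooth on $\mathbb R\times[0,1]$. There is $u\in C^\infty(\overline\Omega)$ with $|\nabla u|<1$ on $\overline\Omega$ and*
$$\operatorname{div}X=\omega z^{-2}\lambda\ \text{ in }\Omega,\qquad u=0\ \text{ on }\Sigma.\tag{9}$$
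*Moreover $u<0$ in $\Omega$ and $\partial_\nu u>0$ on $\Sigma$.*

*Proof.* Constants in this proof may depend on $M,\Omega,o,\kappa,\lambda$. Any three points of $M$ lie in a totally geodesic $\mathbb C\mathrm H^2$. With $y_o=\nabla_xk(x,o)$, the distance formula of the ball model therefore gives
$$e^{2\varphi}=\frac{(1-\langle y_o,y\rangle)^2+P_{y_o}(y,y)}{(1-|y_o|^2)\,z^2}.$$
So $\varphi=-\log z+\psi$, where $\psi$ is smooth on the compact set $\{x\in\overline\Omega,\ |y|\le1\}$.

Equation (9) reads $\operatorname{tr}(\mathsf aB)=\lambda$, where $\mathsf a(\xi,\xi)=z^2\|G^{-1}\xi\|^2$ is positive definite. Differentiating $X=e^{\kappa\varphi-hu}(y+z^2\psi_y)$ gives
$$\mathsf a=\mathsf a_0+\kappa z^{-2}y\otimes y,\qquad \mathsf a_0=I+2(\kappa-1)\,y\odot\psi_y+z^2(\psi_{yy}+\kappa\,\psi_y\otimes\psi_y).$$
Put $U=\nabla^2u$ and $\theta=-\log z$, so that $\nabla\theta=z^{-2}Uy$. Then (9) is the case $t=1$ of
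$$\operatorname{tr}(\mathsf aU)=\operatorname{tr}(\mathsf a_0U)+\kappa\langle y,\nabla\theta\rangle=t\,b,\qquad u|_\Sigma=0,\tag{10}$$
where $b=\operatorname{tr}(\mathsf a_0S(y))+\kappa s+\lambda$. Both $\mathsf a_0$ and $b$ are smooth up to $|y|=1$.

We bound $\theta$ for all solutions with $|\nabla u|<1$ and $0<t\le1$. Note that $|u|\le d_0:=\operatorname{diam}\Omega$.

*Sign.* Where $y=0$ we have $b>0$, so $U\le0$ is impossible there. Hence $u$ has no interior maximum, and $u<0$ in $\Omega$. If the nonnegative function $\partial_\nu u$ vanished at a point of $\Sigma$, its tangential gradient would vanish too. This would give $y=0$ and $U\le0$ at that point. So $\partial_\nu u>0$.

*Boundary estimate.* Each $x_*\in\Sigma$ lies on the boundary of a ball $B_{r_0}(x_0)$ disjoint from $\Omega$, with $r_0$ independent of $x_*$. Let $r=\operatorname{dist}(\cdot,x_0)-r_0$, which takes values in $[0,d_0]$ on $\overline\Omega$. Define
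$$\underline u=-\int_0^r\sqrt{1-\delta^2e^{2\Lambda r'}}\,dr'.$$
For this function, $\langle y,\nabla\theta\rangle=\Lambda|y|$. If $\delta$ is small in terms of $\Lambda$, then $|y|\ge\frac12$ and $\nabla^2\underline u$ is bounded independently of $\Lambda$.

For large $\Lambda$, the left side of (10) for $\underline u$ therefore exceeds $\sup_{|u|\le d_0}|b|$. So $\underline u-u$ has no interior maximum. Hence $\underline u\le u\le0$, with equality at $x_*$, and $u$ satisfies $z\ge\delta$ on $\Sigma$.

*Interior estimate.* Suppose $\theta+\Lambda_1u^2$ has an interior maximum at a point where $z\le z_0$, with $z_0$ small in terms of $\Lambda_1$. There $\nabla\theta=-2\Lambda_1uy$, so $z|\nabla\theta|\le1$ and $|Uy|\le1$. Differentiating (10) along $y$, and differentiating $\theta$ twice, we get
$$\operatorname{tr}(\mathsf a_0\nabla_yU)+\kappa\nabla^2\theta(y,y)=O(1+|U|),\qquad z^2\nabla^2\theta=\nabla_yU+U^2+O(1).$$
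The constants do not depend on $\Lambda_1$. Using the form of $\mathsf a_0$ and $|Uy|\le1$,
$$z^2\operatorname{tr}(\mathsf a\nabla^2\theta)=\operatorname{tr}(\mathsf a_0U^2)+O(1+|U|)\ge\tfrac12|U|^2-O(1+|U|)\ge-K_1,$$
with $K_1$ independent of $\Lambda_1$. For small $z_0$ we also have
$$z^2\operatorname{tr}(\mathsf a\nabla^2u^2)=2z^2\mathsf a(y,y)+2z^2u\,tb\ge1.$$
Choosing $\Lambda_1>K_1$ contradicts maximality. Hence
$$\theta\le-\log\min(z_0,\delta)+\Lambda_1d_0^2 .$$

*Existence.* We now have $|\nabla u|\le1-2\delta_1$ for a fixed $\delta_1>0$, so (10) is uniformly elliptic on its solutions. The Ladyzhenskaya–Ural'tseva estimate [GT, Theorem 13.7] turns the $C^1$ bound into a bound $\|u\|_{C^{1,\alpha}}<K_2$ for some $\alpha>0$. Let
$$\mathcal U=\{v\in C^{1,\alpha}(\overline\Omega):\ v|_\Sigma=0,\ \|v\|_{C^{1,\alpha}}<K_2,\ \max|\nabla v|<1-\delta_1\}.$$
For $v\in\overline{\mathcal U}$, let $\mathcal Tv$ solve the linear Dirichlet problem with $\mathsf a$ and $b$ frozen at $v$. The map $\mathcal T$ is compact. Solutions of $v=t\mathcal Tv$ are smooth by Schauder theory, and none lies on $\partial\mathcal U$ for $0\le t\le1$. The Leray–Schauder degree gives a fixed point of $\mathcal T$. ∎

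## 4. A divergence identity

Let $u$ be given by Proposition 1, and put
$$f=e^{2u},\quad \rho=1-f,\quad \tau=\sqrt{1-fz^2},\quad \mathcal H(\tau)=\frac{n-1}{\tau}+(\ell-1)\tau,\quad \Pi=I-\frac f{\tau^2}\,y\otimes y .$$
Then $\tau^2=\rho+fs=s+\rho z^2$. So $0<\tau<1$ on $\overline\Omega$, and $\rho,s\le\tau^2$. The function $\tau$ is constant along models. Moreover
$$\nabla\tau=\frac f\tau By,\qquad \partial_y(y/\tau)=\Pi/\tau.$$

For a parameter $\gamma\ge0$ define
$$\chi=\frac1{1+\gamma z},\qquad \eta=1-\chi=\gamma z\chi,\qquad \epsilon_1=\frac{\eta(2+\rho\chi)}{n-\ell},\qquad \epsilon=\rho z^2\chi+s\epsilon_1,$$
$$T=\rho\chi\,\pi+\epsilon(I-\pi)=\epsilon I+(\rho\chi-\epsilon_1)(y\otimes y+P_y).$$
The tensor $T$ is smooth, including at $y=0$. Note that $2z^2\partial_s\chi=\eta\chi$.

Let $\zeta$ be a smooth function of $\tau^2$, and set
$$W=W'+(H-\mathcal H(\tau))X,\qquad W'=\frac f\tau\Big(\Pi BX-\operatorname{tr}(\Pi B)X+\zeta\,T\,\mathcal P(B)X\Big).$$
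Finally put
$$\alpha=z^{-2}G\Pi G=I-P_y-\tau^{-2}y\otimes y,\qquad \sigma=z^{-2}GTG=\rho z^2\chi\,\pi+\epsilon(I-\pi).$$
Both are diagonal in the basis $e_i$, with entries $\alpha_i$ and $\sigma_i$. Explicitly, $\alpha_0=\rho z^2/\tau^2$, $\alpha_a=z^2$ for $0<a<\ell$, and $\alpha_j=1$ for $j\ge\ell$.

**Proposition 2.** *We have $\int_\Omega\operatorname{div}W=0$, and*
$$\frac{\tau}{f\omega z^2}\operatorname{div}W=N^2+R+2(1-\zeta)\hat C(y,p)+\frac{\lambda}{fz^4}\Big(\tau H-\tau\mathcal H(\tau)-fz^2\operatorname{tr}(\alpha C)\Big),\tag{11}$$
*where*
$$N^2=\sum_i\alpha_i\|C_i\|^2,\qquad R=\zeta\sum_i\sigma_i\,\mathfrak m(C_i,\hat C_i)+\frac\tau{z^2}\sum_i\big\langle\partial_{Be_i}(\zeta T/\tau)\,e_i,\ G\hat Cp\big\rangle .$$

*Proof.* On $\Sigma$ we have $f=1$ and $y=\tau\nu$. So $\Pi$ is the tangential projection and $T\nu=0$. Also
$$\operatorname{tr}(\Pi B)=\tau H-(n-1)-(\ell-1)\tau^2=\tau(H-\mathcal H(\tau)).$$
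Hence $\langle W,\nu\rangle=0$, which proves the first assertion.

We next compute $\operatorname{div}W'$ for an arbitrary function $u$. If $B$ is replaced by $\xi\otimes\xi$, then $\langle W',\xi\rangle=0$ by (2). So the totally symmetric part of $\nabla^3u$ does not appear in $\operatorname{div}W'$. By the Ricci identity, the remaining part of $\nabla^3u$ depends only on $y$.

Thus $\operatorname{div}W'$ is a polynomial of degree at most two in $B$, with coefficients depending on the 1-jet. Its constant term is zero, because $W'$ vanishes on models.

*The quadratic part* arises by applying $\partial_{Be_i}$ to the coefficients of $W'$, pairing with $e_i$, and summing. Since $\Pi/\tau$ is the Jacobian of $y/\tau$, the two terms containing its derivative cancel. By (1) and the definition of $\mathfrak m$, what remains is
$$\frac{f\omega z^2}{\tau}(N^2+R)-\frac f\tau\operatorname{tr}(\Pi B)\operatorname{div}X .$$

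*The linear part* can be found by linearizing at a model in an arbitrary direction $\dot u$. Use Klein coordinates $w$ centred at the centre of the model. By (5), the linearization of $C$ is the flat Hessian $\partial_w^2\dot u$, which we again call $C$. The flux density $z^{-h-2}GW'$ becomes
$$\frac{f\omega z^2}{\tau z^{h+2}}\Big(\alpha Cp-\operatorname{tr}(\alpha C)\,p+\zeta\sigma\hat Cp\Big).$$
Here the prefactor, $p$, $\tau$ and $\zeta$ are constant. Third derivatives cancel as before, so the flat divergence of the bracket is
$$\langle\operatorname{div}\alpha,Cp\rangle-\operatorname{tr}\big((\partial_p\alpha)C\big)+\zeta\langle\operatorname{div}\sigma,\hat Cp\rangle ,$$
with all derivatives taken in $w$ at fixed $\tau$.

We have $\operatorname{div}P_w=-(\ell-1)w$ and $\operatorname{div}(w\otimes w)=(n+1)w$. So the first two terms add up to
$$\Big(\ell-1-\frac{n-1}{\tau^2}\Big)C(w,p)+2\hat C(w,p)=\mathcal H'(\tau)C(w,p)+2\hat C(w,p).$$
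Also $\operatorname{div}\pi=(n-\ell)w/s$ and $\rho z^2=\tau^2-s$. Hence
$$\operatorname{div}\sigma=\big(-2\chi+\rho\eta\chi-(n-\ell)\epsilon_1\big)w=-2w .$$
The linear part of $\operatorname{div}W'$ is therefore
$$\frac{f\omega z^2}{\tau}\Big(\mathcal H'(\tau)C(y,p)+2(1-\zeta)\hat C(y,p)\Big).$$

Finally,
$$\operatorname{div}\big((H-\mathcal H)X\big)=-\frac{f\omega z^2}{\tau}\mathcal H'(\tau)C(y,p)+(H-\mathcal H)\operatorname{div}X.$$
Adding the three contributions and using (9) gives (11). ∎

## 5. Proof of part (a)

We may assume $n>16$, so $F=\mathbb C$ or $\mathbb H$. Take $e_a=J_ae_0$ for $a<\ell$. Choose
$$\lambda=0,\qquad \zeta=1,\qquad \kappa=n^{5/9},\qquad \gamma=n^{2/3}.$$
In this section all implied constants are absolute. By (8), the equation is
$$\sum_i\mathfrak m(C_i,e_i)=0.\tag{12}$$
Put
$$A^2=\sum_{j\ge\ell}\|C_j\|^2,\qquad V_0^2=\sum_{a<\ell}\|C_a\|^2,\qquad V^2=\frac\rho{\tau^2}\|C_0\|^2+\sum_{0<a<\ell}\|C_a\|^2 .$$
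Then $N^2=A^2+z^2V^2$. Let $\mathcal N=A^2+\eta z^2V^2$. We will prove the pointwise inequality
$$N^2+R\ge\big(1-O(n^{-1/18})\big)\,\mathcal N.\tag{13}$$

### Step 1. The form of $R$

We have $s\,\partial_v\pi=2\sum_{a<\ell}J_av^\perp\odot J_ay$. It follows that
$$\sum_i s(\partial_{Be_i}\pi)e_i=\big((B-\mathcal P(B))y\big)^\perp+\operatorname{tr}\big((I-\pi)B\big)\,y .$$
Write $t_L=\operatorname{tr}(\pi C)$ and $t_\perp=\operatorname{tr}((I-\pi)C)$. Let $\langle\cdot,\cdot\rangle_L$ and $\langle\cdot,\cdot\rangle_\perp$ be the inner products of the respective components. Put
$$D=\langle(C-\hat C)y,\hat Cp\rangle_\perp+t_\perp\hat C(y,p).$$
Then $R=R_1+R_2+R_3$, where, with $\partial_s$ taken at fixed $u$,
$$\begin{aligned}
R_1&=\rho\chi z^2\Big(\sum_{a<\ell}\mathfrak m(C_a,\hat C_a)+D\Big),\\
R_2&=\epsilon\sum_{j\ge\ell}\mathfrak m(C_j,\hat C_j)+2z^2\tau\,\partial_s(\epsilon/\tau)\,\langle Cy,\hat Cp\rangle_\perp-\epsilon_1z^2D,\\
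R_3&=\rho\chi z^2\Big(\eta-\frac{fz^2}{\tau^2}\Big)\langle Cy,\hat Cp\rangle_L .
\end{aligned}$$

### Step 2. Basic bounds

Let $\mu=z+|q^L|$ and $\beta=|p^\perp|=|q^\perp|$. Then
$$\beta^2\le2(1-|p^L|)\le2\mu,\qquad\text{so}\qquad \beta/\mu\lesssim z^{-1/2}.\tag{14}$$
By (7), for every vector $v$ and every $a<\ell$,
$$|\langle y,v\rangle|+|v^\perp|+|\langle J_aq,v\rangle|+\sqrt\kappa\,|\langle p,v\rangle|+\mu|v|\lesssim\|v\|.$$
For the last term, use $z|v|\le\|v\|$ and
$$|q^L|^2|v^L|^2=\sum_{a<\ell}\big(\langle J_aq,v\rangle-\langle J_aq^\perp,v^\perp\rangle\big)^2.$$

Apply these bounds to the columns of the symmetric matrix $C$. Since each $J_a$ preserves $L$ and $L^\perp$, we obtain
$$\begin{aligned}
|(Cy)^\perp|+|(\hat Cq)^\perp|+\sqrt\kappa\,|(Cp)^\perp|+\mu\Big(\sum_{j\ge\ell}\big(|C_j|^2+|\hat C_j|^2\big)\Big)^{1/2}&\lesssim A,\\
|(Cy)^L|+|(\hat Cq)^L|+\sqrt\kappa\,|(Cp)^L|+\mu\Big(\sum_{a<\ell}\big(|C_a|^2+|\hat C_a|^2\big)\Big)^{1/2}&\lesssim V_0 .
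\end{aligned}\tag{15}$$
We also have $|t_L|\lesssim V_0/\mu$ and $|t_\perp|\le\sqrt n\,A$.

Formula (6) gives $|\mathfrak m(v,v')|\lesssim\sqrt\kappa\,\|v\|\,|v'|$. For $v'\perp L$ it gives, more precisely,
$$\mathfrak m(v,v')=\langle v,v'\rangle+\sum_{a<\ell}l_a(v)\langle J_ap^\perp,v'\rangle,\qquad |l_a(v)|\lesssim\sqrt\kappa\,\|v\|.\tag{16}$$

Errors will be absorbed using the following consequences of the definitions:
$$\rho V_0\le V,\qquad \frac{\rho}{\tau^2}V_0^2\le V^2,\qquad \chi z=\frac\eta\gamma,\qquad \eta zAV\le\mathcal N,\qquad \chi z^{3/2}AV\le\gamma^{-1/2}\mathcal N.\tag{17}$$

### Step 3. The term $R_1$

The symmetric matrix $E=C+\hat C=\sum_{a<\ell}J_a^TCJ_a$ commutes with every $J_a$. Hence
$$Ee_a=t_Le_a+J_a\xi,\qquad\text{where }\ \xi=(Ee_0)^\perp\ \text{ and }\ |\xi|\lesssim A/\mu.$$
Also $\sum_a\langle C_a,J_a\xi\rangle=\langle Ee_0,\xi\rangle=|\xi|^2$.

By (12), (16) and Cauchy–Schwarz,
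$$\sum_{a<\ell}\mathfrak m(C_a,e_a)=-\sum_{j\ge\ell}\mathfrak m(C_j,e_j)=-t_\perp+O(\sqrt\kappa\,\beta A).$$
Writing $\hat C_a=Ee_a-C_a$ and using (14) and (16), we get
$$\sum_{a<\ell}\mathfrak m(C_a,\hat C_a)=-V_0^2-t_Lt_\perp+|\xi|^2+O\big(\sqrt{\kappa/z}\,AV_0\big).$$

On the other hand, (15) gives
$$((C-\hat C)y)^\perp=-|y|\xi+O(A),\qquad (\hat Cp)^\perp=|y|\xi+O(A),$$
$$\hat C(y,p)=s\,t_L-C(y,y)+\hat C(y,q)=t_L+O(V_0).$$
Therefore
$$D=-s|\xi|^2+t_Lt_\perp+O\big(A^2/z+\sqrt n\,AV_0\big).$$

In $R_1$ the terms $t_Lt_\perp$ cancel, and $|\xi|^2-s|\xi|^2\ge0$. By (17),
$$R_1\ge-\chi z^2V^2-O\Big(\sqrt{\kappa/\gamma}+\frac{\sqrt n}{\gamma}\Big)\mathcal N .$$
Since $N^2-\chi z^2V^2=\mathcal N$, this says $N^2+R_1\ge(1-O(n^{-1/18}))\mathcal N$.

### Step 4. The term $R_2$

We have $\epsilon_1\lesssim\eta/n\le\gamma z/n$. Using $\rho,s\le\tau^2$ and $2z^2\partial_s\chi=\eta\chi$, we find
$$\frac{\epsilon}{\tau^2}+z^2|\partial_s\epsilon|\lesssim z\Big(\frac1\gamma+\frac\gamma n\Big)\lesssim z\,n^{-1/3}.$$
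By (15), the first two terms of $R_2$ are $O(\sqrt\kappa\,n^{-1/3}A^2)$.

By (3), $|\hat C(y,p)|\lesssim V/z$. So $z^2|D|\lesssim A^2+\sqrt n\,zAV$, and the third term is $O(n^{-1/2}\mathcal N)$. Thus $|R_2|\lesssim n^{-1/18}\mathcal N$.

### Step 5. The term $R_3$

By (15), $|\langle Cy,\hat Cp\rangle_L|\lesssim V_0^2/z$. So by (17) the part of $R_3$ containing $fz^2/\tau^2$ is $O(\mathcal N/\gamma)$.

The other part needs a better bound. Since $\hat C=E-C$ and $(Ep)^L=t_Lp^L+O(\beta|\xi|)$,
$$\langle Cy,\hat Cp\rangle_L=t_L\,C(y,p)+O\big(\kappa^{-1/2}V_0^2+z^{-1/2}AV_0\big).$$
By (6), equation (12) says
$$\operatorname{tr}C-\hat C(y,y)+\hat C(q,q)+(\kappa-1)C(p,p)=0.$$
Substituting $\hat C(y,y)=s\,t_L-C(y,y)$ and $p=y+q$ gives
$$-\kappa\,C(y,p)=t_\perp+z^2t_L+\big\langle q,\ \hat Cq-Cy+(\kappa-1)Cp\big\rangle=t_\perp+O\big(\sqrt\kappa\,(\mu V_0+\beta A)\big).$$
Since $|t_L|\lesssim V_0/\mu$, it follows that
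$$|\langle Cy,\hat Cp\rangle_L|\lesssim\frac{\sqrt n}{\kappa z}AV_0+\kappa^{-1/2}V_0^2+z^{-1/2}AV_0 .$$
Multiplying by $\rho\chi\eta z^2$ and using (17), we obtain
$$|R_3|\lesssim\Big(\frac{\sqrt n}{\kappa}+\kappa^{-1/2}+\gamma^{-1/2}\Big)\mathcal N\lesssim n^{-1/18}\mathcal N .$$
This proves (13).

### Conclusion

Choose $n_0$ so that the right side of (13) is at least $\mathcal N/2$ for $n\ge n_0$. Proposition 2 gives
$$0=\int_\Omega\operatorname{div}W\ge\frac12\int_\Omega\frac{f\omega z^2}{\tau}\,\mathcal N .$$
Hence $\mathcal N=0$. Since $\rho>0$ and $\eta>0$ in $\Omega$, we get $C=0$. So $\Sigma$ is a geodesic sphere. ∎

## 6. Proof of part (b)

By (a), only finitely many spaces remain, so constants may now depend on $M$. Take $\kappa=2$ and $\gamma=0$, so that $T=\rho\,(z^2I+y\otimes y+P_y)$.

Let $\tau_0\le\frac14$ be small. Choose $0\le\zeta\le1$ with $\zeta=1$ for $\tau^2\le\tau_0^2$, with $\zeta=0$ for $\tau^2\ge4\tau_0^2$, and with $|d\zeta/d\tau|\le2/\tau_0$. Apply Proposition 1 with $\lambda=(1-\zeta)f$.

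Where $\tau\ge2\tau_0$ we have $R=0$. Where $\tau\le2\tau_0$ we have $z^2\ge\frac34$ and $|\partial_y\tau|\le1$, so
$$|R|\lesssim\frac\rho\tau\,|C|^2\lesssim\tau N^2 .$$
Fix $\tau_0$, depending only on $M$, so that $|R|\le\frac12N^2$ everywhere.

By (3) and (7), $|\hat C(y,p)|\lesssim N/z^2$ and $|\operatorname{tr}(\alpha C)|\lesssim N$. Also $\tau\mathcal H(\tau)\le h$, and $\tau\ge\tau_0$ wherever $\zeta\ne1$. For $H>0$ and some $K=K(M)$, identity (11) therefore gives
$$\begin{aligned}
\frac{\tau}{f\omega z^2}\operatorname{div}W&\ge\tfrac12N^2-(1-\zeta)\frac{KN}{z^2}+(1-\zeta)\frac{\tau_0H-h}{z^4}\\
&\ge\tfrac14N^2+(1-\zeta)\frac{\tau_0H-h-K^2}{z^4}.
\end{aligned}$$
If $H\ge(h+K^2)/\tau_0$, then $\int_\Omega\operatorname{div}W=0$ forces $N=0$. Hence $C=0$ in $\Omega$, and $\Sigma$ is a geodesic sphere. ∎
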